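# Mass inflation and regular Cauchy horizons in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Small circularly symmetric perturbations of charged or rotating three dimensional black holes by a massive scalar field are followed from initial data to the Cauchy horizon, with full back reaction and no assumed radiation tail. For a rotating hole and a field of conformal dimension $\Delta>2$, mass inflation is generic if $r_+\ge(2\Delta+1)r_-$ and absent otherwise. It is also generic for weakly charged holes. However, for every non-extremal hole and every $k$, a sufficiently heavy field gives an open set of data whose evolutions continue through the Cauchy horizon as $C^k$ solutions. Strong cosmic censorship therefore fails in this symmetry class.

---

Three dimensional gravity with a negative cosmological constant has black holes [1] whose interiors resemble those of Kerr and Reissner-Nordström, and its field equations are simple enough for back reaction to be controlled. A recent example is the proof of weak cosmic censorship for circularly symmetric scalar collapse [2]. Two questions about the inner (Cauchy) horizon can be posed in this setting.

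The first is whether the mass function diverges there. This effect, mass inflation, was found in null dust models by Poisson and Israel and by Ori [3]. It has since been proved for asymptotically flat spherical holes with a scalar field [4], and there are now instability theorems for Kerr [5]. With a cosmological constant, the non-linear theorems known to us prescribe the decay of the field along the event horizon [6]. In three dimensions, Husain [7] obtained mass inflation for the charged hole from Ori's thin shell model with an assumed power law influx, and Chan, Chan and Mann added rotation [8]. Bhattacharjee, Kumar and Sarkar [9] found a threshold spin in this model, after selecting by hand the quasinormal mode that supplies the influx.

The second question is how smooth the horizon is when the mass stays finite. Dias, Reall and Santos [10] showed that a test field on a rapidly rotating hole can have arbitrarily many derivatives there. Numerical collapse calculations support a violation of strong cosmic censorship at large spin [11], and test fields on the charged hole are examined in [12]. We know of no proof that such smoothness survives back reaction.

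This paper treats both questions for the full field equations in circular symmetry. We derive the tail from the initial data, so that the results are unconditional. They prove mass inflation without a shell or an assumed influx, show that the threshold suggested by [9,10] is exact, and give a non-linear counterexample to $C^2$ strong cosmic censorship in this class.

We set $\Lambda=-1$ and use the Lagrangian $\mathcal R+2-|\nabla\phi|^2-\mu^2\phi^2-\frac12F^2$, with $\phi$ real, $\mu>0$ and $\Delta=1+\sqrt{1+\mu^2}$. The metric is

$$ds^2=g_2+r^2(d\theta+\omega)^2, \tag{1}$$

where $g_2$ is two dimensional and no field depends on $\theta$. We allow either a charge $q$ or an angular momentum $J$. The Maxwell and mixed Einstein equations make $F$ and $d\omega$ equal to $q/r$ and $J/r^3$ times the volume form of $g_2$. With

$$f(r)=r^2-M-q^2\ln r+\frac{J^2}{4r^2},\qquad qJ=0, \tag{2}$$

the remaining equations, written on $g_2$, are

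$$\begin{gathered}\nabla\nabla r=\tfrac12\left(f'-\mu^2r\phi^2+r|\nabla\phi|^2\right)g_2-r\,d\phi\otimes d\phi,\\ \nabla\cdot(r\nabla\phi)=\mu^2r\phi,\qquad \mathcal R_2=|\nabla\phi|^2+\mu^2\phi^2-f''.\end{gathered} \tag{3}$$

The third follows from the other two wherever $dr\neq0$. The mass function is

$$m=M+f(r)-|\nabla r|^2. \tag{4}$$

We assume that the convex function $f$ has two simple zeros $0<r_-<r_+$. Put $\kappa_+=f'(r_+)/2$ and $\kappa=-f'(r_-)/2$, and fix $r_0<r_+$ with $f'(r_0)>0$.

In advanced coordinates, write

$$g_2=-hA\,dv^2+2h\,dv\,dr,\qquad \psi=\sqrt r\,\phi. \tag{5}$$

We impose reflecting (Dirichlet) conditions at infinity, with total mass $M$. Two components of the first equation in (3) then give

$$h=\exp\Big[-\int_r^\infty\Big(\psi_r-\frac{\psi}{2r}\Big)^2dr\Big],\qquad A=f+\int_r^\infty\big[(1-h)f'+\mu^2h\psi^2\big]dr. \tag{6}$$

The wave equation is $2\psi_{vr}+(A\psi_r)_r=V\psi$, where $V=\mu^2h+A_r/2r-A/4r^2$. Integrated from infinity, it reads

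$$\psi_v=L_{A,V}\psi:=-\tfrac12A\psi_r-\tfrac12\int_r^\infty V\psi\,dr. \tag{7}$$

The last component of (3) is checked below. The free datum is $\psi_0(r)$ on the ray $v=0$, $r\ge r_0$. It is measured by

$$\|\psi\|_n^2=\int_{r_0}^\infty r^{2n+a}(\partial_r^n\psi)^2dr,\qquad 1<a<2\Delta-3. \tag{8}$$

We denote by $X_n$ the completion in this norm of the smooth functions vanishing at large $r$.

The unperturbed hole has $h=1$ and $A=f$, with potential $V_0$ and operator $L$. A *mode* is a solution $\psi=e^{sv}R(r)$ on this background, with $R$ analytic at $r_+$ and $O(r^{1/2-\Delta})$ at infinity. Let $\alpha$ be the infimum of $-\mathrm{Re}\,s$ over all modes, and let $\beta=\alpha/\kappa$. This ratio is familiar from the linear theory of Cauchy horizons [13].

**Theorem.** *We have $\alpha>0$. Each of the following holds on the ball of data $\|\psi_0\|_n<\epsilon$, for $n$ sufficiently large and $\epsilon$ sufficiently small.*

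*(i) Let $0<\gamma<\alpha$. The solution exists for all $v\ge0$, $r\ge r_0$, and approaches the black hole (2) at least as fast as $e^{-\gamma v}$. Its interior has a Cauchy horizon at $v=\infty$, to which the metric and $\phi$ extend continuously. If $\beta>1/2$, then $m$ has a finite limit at each point of this horizon.*

*(ii) Let $k\ge1$ be an integer with $k<\min(\beta,\Delta-1)$, and take $a>2k-1$. Then every solution continues locally through the Cauchy horizon as a $C^k$ solution, in infinitely many ways. For any given hole and any $k$, the condition holds once $\mu$ is large. For a rotating hole it holds whenever $\Delta r_-/(r_++r_-)>k$.*

*(iii) Let $J\ne0$ and $\beta'=\Delta r_-/(r_+-r_-)$. If $\beta'>1/2$, then $m$ has a finite limit at each point of the Cauchy horizon for all data. If $\beta'\le1/2$, that is $r_+\ge(2\Delta+1)r_-$, then $m$ diverges at each point for an open dense set of data. It grows as $e^{(1-2\beta')\kappa v}$, or as $v$ when $\beta'=1/2$.*

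*(iv) Let $J=0$, and fix $r_+$ and $\mu$. For every sufficiently small $q\neq0$, $m$ diverges at each point of the Cauchy horizon for an open dense set of data.*

Here the Cauchy horizon means the portion that bounds the development of the data.

We begin the proof in the region $r\ge r_0$, where the arguments also apply to $q=J=0$. We use weighted Hardy inequalities, as in the stability proof for Schwarzschild-AdS [14], and the fact that each radial derivative strengthens the red shift [15].

Write $\psi^{(j)}=\partial_r^j\psi$, and let $[\psi]_n$ be the norm (8) with $a+1$ in place of $a$. For $p>0$, integration by parts and the Schwarz inequality give

$$\frac p2\int_\rho^\infty r^{p-1}\chi^2dr+\frac12\rho^p\chi(\rho)^2=-\int_\rho^\infty r^p\chi\chi'\,dr\le\frac2p\int_\rho^\infty r^{p+1}\chi'^2dr. \tag{9}$$

Hence $\|\psi\|_j\le C\|\psi\|_n$ and $|\psi^{(j)}|\le Cr^{-j-(1+a)/2}\|\psi\|_n$ for $j<n$.

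Call two pairs of coefficients *$\eta$-close to order $n$* if

$$|\partial_r^j(A-\tilde A)|\le\eta r^{1-j}\quad(j\le n),\qquad|\partial_r^j(V-\tilde V)|\le\eta r^{-1-j}\quad(j<n). \tag{10}$$

By (6) and the pointwise bounds, the pairs built from small $\psi$ and $\tilde\psi$ have this property with $\eta=C(\|\psi\|_n+\|\tilde\psi\|_n)\|\psi-\tilde\psi\|_n$. By the Leibniz rule, (10) implies

$$\|(L_{A,V}-L_{\tilde A,\tilde V})\chi\|_n\le C\eta\|\chi\|_{n+1}. \tag{11}$$

**Lemma 1.** *Given $\Gamma>0$, for each large $n$ there are $\delta,\eta,C>0$ such that*

$$2\langle L_{A,V}\psi,\psi\rangle_n\le-2\Gamma\|\psi\|_n^2-\delta[\psi]_n^2+C\|\psi\|_{n-1}^2 \tag{12}$$

*whenever $[\psi]_{n+1}<\infty$ and $(A,V)$ is $\eta$-close to $(f,V_0)$ to order $n$. If $a=2$ and $\mu$ is large enough, then (12) holds for $L$, at some order $n$, with $C=0$.*

*Proof.* Put $p=2n+a$. Since $V_0=\mu^2+\frac34+O(r^{-2}\ln r)$ and $f''=2+O(r^{-2})$, one integration by parts gives

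$$2\langle L\psi,\psi\rangle_n=\tfrac12\,r^pf\,(\psi^{(n)})^2\Big|_{r_0}-\int_{r_0}^\infty r^pD\,(\psi^{(n)})^2dr+\big[n(n-1)-\mu^2-\tfrac34\big]I+E, \tag{13}$$

where

$$D=(n-\tfrac12)f'-\frac{pf}{2r},\qquad I=-\int_{r_0}^\infty r^p\psi^{(n-1)}\psi^{(n)}dr,\qquad|E|\le C\|\psi\|_n\|\psi\|_{n-1}.$$

The constant bounding $E$ does not depend on $\mu$. The boundary term is non-positive because $f(r_0)<0$.

The function $rf'-f$ is positive at $r_0$, increasing, and asymptotic to $r^2$. Therefore $D\ge(c_1n-c_2)r$ with $c_1>0$. We take $n$ so large that $D\ge r+2\Gamma+2$.

By (9), $I\ge\frac p2r_0\|\psi\|^2_{n-1}$. For fixed $n$ and large $\mu$, the term in $I$ and one unit of $\|\psi\|_n^2$ absorb $E$. This proves the last assertion.

For general $\mu$, discard the term in $I$ if its coefficient is negative. Otherwise split $I$ at a large radius $\rho$. The inner part is bounded in the same way as $E$, and the outer part is bounded by (9). At large $r$ we have $D=(n-1-\frac a2)r+O(1)$, while

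$$n-1-\frac a2-\frac2p\Big[n(n-1)-\mu^2-\frac34\Big]=\frac2p\Big[\Big(\Delta-\frac32\Big)\Big(\Delta-\frac12\Big)-\frac a2\Big(\frac a2+1\Big)\Big]>0 .$$

So for large $\rho$ and small $\delta$, the net damping coefficient is at least $\delta r+2\Gamma+2$ everywhere. One unit absorbs $E$, at the price of $C\|\psi\|_{n-1}^2$. The other absorbs the change from $L$ to $L_{A,V}$. Indeed, after the same integration by parts, this change contributes at most $C\eta\|\psi\|_n^2$ and preserves the sign of the boundary term. ∎

Applied to a mode, the last assertion gives $\alpha\ge\Gamma$. Thus $\beta\to\infty$ as $\mu\to\infty$ for every fixed hole, as claimed in (ii).

From now on $\Gamma$ exceeds every decay rate that is used. We take $n$ so large that Lemma 1 holds at orders $n-3,\dots,n$ and $\Gamma<(n-3)\kappa_+$.

Solutions are constructed by Galerkin's method, in the manner of [16]. Project (7) orthogonally in $X_n$ onto increasing finite dimensional spaces, whose $n$th derivatives form a dense family of test functions on $(r_0,\infty)$. For small data, (12) bounds $\sup\|\psi\|_n^2+\int[\psi]_n^2dv$ on any given interval $[0,v_1]$, uniformly in the projection. The product of $\psi$ with each fixed basis function has a bounded $v$ derivative. A subsequence therefore converges weakly in $X_n$ at each $v$, and hence locally in $C^{n-1}$.

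The tails of the integrals in (6) and (7) are uniformly small. So the limit satisfies the $n$th radial derivative of (7). It satisfies (7) itself because both sides vanish at infinity. The part of $\int\|\psi\|_{n-1}^2dv$ coming from $r>\rho$ is at most $C\rho^{-1}\int[\psi]_n^2dv$, so this integral converges as well. The limit thus obeys

$$\|\psi(v)\|_n^2+\delta\int_0^ve^{2\Gamma(t-v)}[\psi]_n^2dt\le e^{-2\Gamma v}\|\psi_0\|_n^2+C\int_0^ve^{2\Gamma(t-v)}\|\psi\|_{n-1}^2dt. \tag{14}$$

The difference $\chi$ of two such solutions satisfies $\chi_v=L_{A,V}\chi$, up to a source bounded in $X_{n-1}$ by $C\epsilon^2\|\chi\|_{n-1}$, by (11). Lemma 1 at order $n-1$ then gives uniqueness and Lipschitz dependence on the data.

The same construction solves the linear background equation. It gives a semigroup $T(v)$ on $X_n$ that is weakly, and hence strongly, continuous. For data tending weakly to zero, the last integral in (14) tends to zero by the compactness argument just used. So $T(v)$ has essential norm at most $e^{-\Gamma v}$.

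The spectral decomposition of such semigroups [17] now says the following. For $\gamma_*<\Gamma$, the spectrum of the generator in $\mathrm{Re}\,s\ge-\gamma_*$ consists of finitely many eigenvalues of finite multiplicity. If none lies on the boundary line, the projector $P$ onto the sum $W$ of their generalized eigenspaces satisfies

$$\|T(v)(1-P)\|\le Ce^{-\gamma_*v}. \tag{15}$$

As in Warnick's treatment [15], the eigenfunctions are exactly the modes. They solve $2sR'+(fR')'=V_0R$, whose solutions behave as $r^{1/2-\Delta}$ or $r^{\Delta-3/2}$ at infinity. At $r_+$ the exponents are $0$ and $-s/\kappa_+$. By our choice of $n$, a solution that is not analytic there does not lie in $X_{n-2}$. The same is true of generalized eigenfunctions.

To see that $\alpha>0$ we use the argument of Horowitz and Hubeny [18]. For $r\ge r_+$ we have $V_0=\mu^2+(2rf'-f)/4r^2>0$, and so

$$2s\int_{r_+}^\infty R'\bar R\,dr=\int_{r_+}^\infty\big(f|R'|^2+V_0|R|^2\big)dr>0.$$

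Thus $s\neq0$, and $\mathrm{Re}\,s$ is a negative multiple of $|R(r_+)|^2$. An analytic solution can vanish at $r_+$ only if $-s/\kappa_+$ is a positive integer. Every mode therefore decays, and the finiteness of the spectrum gives $\alpha>0$.

For $q=0$ the modes are known [19]. With $\xi=(r_+^2-r_-^2)/(r^2-r_-^2)$, the solution that decays at infinity is

$$\phi=e^{sv}(r+r_+)^{s/\kappa_+}\Big(\frac{r-r_-}{r+r_-}\Big)^{s/2\kappa}\xi^{\Delta/2+s/2\kappa_+}\,{}_2F_1(p_+,p_-;\Delta;\xi),\qquad p_\pm=\frac\Delta2+\frac s{2(r_+\mp r_-)}. \tag{16}$$

It is analytic at $\xi=1$ only when the series terminates. Hence $s=-(r_+\mp r_-)(\Delta+2j)$, with $j=0,1,\dots$. Generalized eigenfunctions are $s$ derivatives of (16), and are admissible as long as the differentiated series terminates. So the multiplicity is one, except where the two families coincide, when it is two.

For $J\neq0$ this gives $\beta=\Delta r_-/(r_++r_-)<\Delta/2<\Delta-1$, which accounts for the last sentence of (ii). The lowest modes of the two families are

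$$\begin{aligned}\phi_1&=e^{s_1v}(r+r_+)^{s_1/\kappa_+}(r-r_-)^{-\beta},& s_1&=-\kappa\beta,\\ \phi_2&=e^{s_2v}(r+r_+)^{s_2/\kappa_+}(r+r_-)^{\beta'},& s_2&=-\kappa\beta'.\end{aligned} \tag{17}$$

We can now derive the non-linear tail. Write (7) as $\psi_v=L\psi+N$, where $\|N\|_{n-1}\le C\|\psi\|_n^3$ by (11). Choose $\gamma<\gamma_1<\alpha$. On $[0,v_1]$, Duhamel's formula gives

$$\|\psi(v)\|_{n-1}\le\big(Ce^{-\gamma_1v}+C(v_1)\epsilon^2\big)\|\psi_0\|_n,$$

with the first constant independent of $v_1$. Inserting this in (14) gives the same bound for $\|\psi(v)\|_n$. Taking $v_1$ large and then $\epsilon$ small, we find $\|\psi(v_1)\|_n\le e^{-\gamma v_1}\|\psi_0\|_n$. The same steps, one order lower, apply to the difference of two solutions. Iteration gives global existence, with

$$\|\psi(v)\|_n\le Ce^{-\gamma v}\|\psi_0\|_n,\qquad\|\psi(v)-\tilde\psi(v)\|_{n-1}\le Ce^{-\gamma v}\|\psi_0-\tilde\psi_0\|_{n-1}. \tag{18}$$

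If $\gamma_*<2\gamma$, then (15), (18) and Duhamel's formula give the sharper statement

$$\|\psi(v)-T(v)c\|_{n-1}\le C\epsilon e^{-\gamma_*v},\qquad c=P\psi_0+\int_0^\infty T(-v)PN\,dv\in W. \tag{19}$$

By (11) and (18), the map $\psi_0\mapsto c-P\psi_0$ has Lipschitz constant $O(\epsilon^2)$. Let $\ell$ be a non-zero linear form on $W$. For small $\epsilon$, $\ell(c)$ is continuous, and is strictly monotone along lines parallel to a fixed vector of $W$ not annihilated by $\ell$. *Hence $\ell(c)\ne0$ on an open dense set of data.*

Time derivatives are obtained from (6) and (7) by induction. For $i<(1+a)/2$ and $i+j\le n-2$ all the integrals converge, and

$$\begin{gathered}|\partial_v^i\partial_r^j\psi|\le C\epsilon e^{-\gamma v}r^{i-j-(1+a)/2},\\ |\partial_v^i\partial_r^j(A-f)|+r^2|\partial_v^i\partial_r^j(h-1)|\le C\epsilon^2e^{-2\gamma v}r^{i-j-a}.\end{gathered} \tag{20}$$

This always covers $i=1$, and covers $i\le k$ under the hypotheses of (ii).

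The remaining component of (3) is the vanishing of

$$\big[A_v-A(\ln h)_v\big]+2r\phi_v(\phi_v+A\phi_r).$$

By (6), the radial derivative of the bracket is $-2\mu^2hr\phi\phi_v-2rA\phi_r\phi_{vr}$. By the wave equation, the other term has the opposite derivative. The sum is $O(r^{1-a})$ by (20), so it is zero. This completes the solution for $r\ge r_0$.

We turn to the interior, which is the future of the spacelike surface $\Sigma=\{r=r_0,\ v\ge0\}$. Let $y=e^{-\kappa v}$, and label outgoing rays by $x$, with $xy=1$ on $\Sigma$. The domain of dependence of $\Sigma$ is $x\ge1$, $0<z\le1$, where $z=xy$. Both coordinates decrease to the future, and the Cauchy horizon will be $y=0$. For $g_2=-e^\sigma dx\,dy$, equations (3) become

$$\begin{gathered}r_{xy}=-\tfrac14e^\sigma(f'-\mu^2r\phi^2),\qquad\sigma_{xy}=-\phi_x\phi_y-\tfrac14e^\sigma(f''-\mu^2\phi^2),\\ \phi_{xy}=-\frac{r_x\phi_y+r_y\phi_x}{2r}-\tfrac14\mu^2e^\sigma\phi,\end{gathered} \tag{21}$$

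together with the constraints

$$r_{yy}-\sigma_yr_y+r\phi_y^2=0,\qquad r_{xx}-\sigma_xr_x+r\phi_x^2=0. \tag{22}$$

By (21), the first expression in (22) is independent of $x$ and the second is independent of $y$. The constraints therefore propagate from $\Sigma$.

The Cauchy data on $\Sigma$ are read off from

$$y\partial_y=-\frac{2\partial_v+A\partial_r}{2\kappa},\qquad x\partial_x=-\frac{A\partial_r}{2\kappa},\qquad e^\sigma=-\frac{hA}{\kappa^2},\qquad y\sigma_y=y\partial_y\ln h-1-\frac{A_r}{2\kappa}. \tag{23}$$

The unperturbed solution is given by $z=e^{-2\kappa r_*(\bar r)}$, where $dr_*=dr/f$, and $e^{\bar\sigma}=-f(\bar r)/\kappa^2z$. Both $\bar r$ and $\bar\sigma$ are analytic functions of $z\in[0,1]$. The deviation $w=(r-\bar r,\sigma-\bar\sigma,\phi)$ obeys a system of the form

$$w_{xy}=G(z,w)+H(z,w)(xw_x+yw_y)+K(z,w)(w_x,w_y). \tag{24}$$

Here $G(z,0)=0$, $K$ is bilinear in $(w_x,w_y)$, and all coefficients are smooth for $0\le z\le1$ and small $w$.

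**Lemma 2.** *Let $0<\lambda\le1$, $\lambda<b$ and $0\le\eta\le(b-\lambda)/2$. Suppose that $|u|+x|u_x|+y|u_y|\le\epsilon x^{-b}$ on $\Sigma$, and that in the past of some point*

$$|u_{xy}|\le C_0\big(|u|+x|u_x|+y|u_y|\big)+\eta|u_y|/x+\epsilon x^{-b}z^{\lambda-1}.$$

*Then, in that region and with $C$ independent of the point,*

$$|u|+x|u_x|\le C\epsilon x^{-b},\qquad|u_y|\le C\epsilon x^{1-b}z^{\lambda-1}. \tag{25}$$

*Proof.* Let $Z_1(z)$ and $Z_2(z)$ be the maxima of $x^b(|u|+x|u_x|)$ and $x^{b-1}(xy)^{1-\lambda}|u_y|$ over the part of this compact region where $xy\ge z$. Then

$$x^b|u_{xy}|\le Z_3(z):=C_0(Z_1+z^\lambda Z_2)+(\eta Z_2+\epsilon)z^{\lambda-1}.$$

Integrating $u_y$ and $u_{xy}$ from $\Sigma$ at fixed $x$ gives

$$Z_1(z)\le C\epsilon+C\int_z^1(Z_1+t^{\lambda-1}Z_2)\,dt.$$

Integrating $u_{xy}$ at fixed $y$ bounds $x^{b-1}z^{1-\lambda}|u_y|$ by $z^{b-\lambda}\big(\epsilon+\int_z^1t^{-b}Z_3\,dt\big)$. Since $Z_1$ and $Z_2$ are monotone,

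$$Z_2(z)\le\epsilon+\frac{C_0Z_1(z)+\eta Z_2(z)+\epsilon}{b-\lambda}+C_0\int_z^1Z_2\,dt.$$

The term in $\eta$ is absorbed on the left. Thus $Z_1+Z_2\le C\epsilon+C\int_z^1t^{\lambda-1}(Z_1+Z_2)\,dt$. The kernel is integrable, so Gronwall's inequality gives (25). ∎

Take $b=\gamma/\kappa$. By (20) and (23), $w$ has data of the required size. As long as $|w|+x|w_x|$ is small, (24) satisfies the hypothesis of Lemma 2, and (25) improves this smallness. The solution therefore exists throughout $x\ge1$, $0<z\le1$, and obeys (25).

Since $z^{\lambda-1}$ is integrable, $w$ and $w_x$ extend continuously to $y=0$. We may choose $\theta$ so that $\omega$ is proportional to $dx$. It is then found by one integration in $y$, and is as regular as $w$.

The mass function is $m=M+f(r)+4e^{-\sigma}r_xr_y$. The first constraint integrates to

$$e^{-\sigma}r_y=(e^{-\sigma}r_y)\big|_\Sigma+\int_y^{1/x}re^{-\sigma}\phi_y^2\,dy. \tag{26}$$

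So $m$ has a finite limit at $(x,0)$ if $\int_0\phi_y^2dy$ converges. When $\beta>1/2$ we may take $\lambda>1/2$, and this completes (i).

Since $r_x>0$ on $\Sigma$, the second constraint and Fatou's lemma give

$$e^{-\sigma}r_x\big|_{(x,0)}\ge\int_x^\infty re^{-\sigma}\phi_x^2\big|_{y=0}\,dx.$$

Also $\phi(x,0)\to0$ as $x\to\infty$. This yields the following criterion, an exact form of the two stream mechanism of [3,4]. *If $\int_0\phi_y^2dy$ diverges, and $\phi(x,0)$ is non-zero for arbitrarily large $x$, then $m$ diverges as a positive multiple of $\int_y\phi_y^2dy$.*

For (ii), take $b>k$ and $\lambda=1$. We claim that

$$|\partial_y^jw|\le C\epsilon x^{j-b}\quad(j\le k),\qquad x|\partial_x\partial_y^jw|\le C\epsilon x^{j-b}\quad(j<k). \tag{27}$$

On $\Sigma$ this follows from (20), (23) and (24), since $\kappa(x\partial_x-y\partial_y)=\partial_v$ there. In the interior we use induction, applying Lemma 2 to $u=\partial_y^jw$ with exponent $b-j>1$. The case $j=0$ is (25). When (24) is differentiated $j$ times, the highest terms are

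$$H(xu_x+yu_y)+K(u_x,w_y)+K(w_x,u_y),$$

and these have the form allowed in the lemma. All other terms are $O(\epsilon x^{j-b})$ by the earlier steps, because each $\partial_y$ costs at most one factor of $x$. This proves (27).

For $j<k$, the functions $\partial_y^jw$ and $\partial_x\partial_y^jw$ now have locally bounded $y$ derivatives, so they extend continuously to $y=0$. The top derivative $u=\partial_y^kw$ satisfies a linear equation $u_x=E_1u+E_2$, whose coefficients are continuous up to $y=0$. Moreover $|E_1|\le C(y+x^{-1-b})$, so $\int_1^{1/y}|E_1|dx$ is bounded. By (27), $u$ differs by $O(X^{k-b})$, for $x\le X$ and $y\le1/X$, from the solution that vanishes at $x=X$. That solution is continuous up to $y=0$. Letting $X\to\infty$ shows that $u$ is too.

The remaining derivatives follow by induction on the total order. Mixed derivatives are given by (24), and pure $x$ derivatives obey linear ordinary differential equations in $y$. Thus $w$ is $C^k$ up to the horizon.

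Now continue $\sigma$ and $\phi$ along one outgoing ray into $y<0$ as arbitrary $C^k$ functions, and determine $r$ there from (22). Solve (21) locally, with data on this ray and on an ingoing ray at small positive $y$. The result is a $C^k$ solution of all the equations, which agrees with ours for $y\ge0$. Different profiles of $\phi$, as a function of affine parameter, give different extensions. This proves (ii).

The size $\epsilon$ in (ii) can be chosen locally uniformly in $M$ and $q$ or $J$. Indeed, neighbouring backgrounds are close in the sense of (10), so the proof of (18) covers them together, and the interior constants vary continuously. The set of data is therefore open also when these parameters vary.

To prove mass inflation we compare $\psi$ with the linear solution $\psi_c=T(v)c$, continued as a function of $(x,y)$ on the background. Let $b_*=\gamma_*/\kappa$, and suppose that $0<\lambda_*<b_*<\min(2b,1)$.

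The metric part $\hat w=(r-\bar r,\sigma-\bar\sigma)$ has data $O(x^{-2b})$ by (20). By (21) and (25), it obeys $|\hat w_{xy}|\le C|\hat w|+Cx^{-2b}z^{\lambda-1}$. Lemma 2 gives $|\hat w|+x|\hat w_x|=O(x^{-2b})$. Then $(r-\bar r)_{xy}=O(x^{-2b})$, and a second use of the lemma gives $(r-\bar r)_y=O(x^{1-2b}z^{\lambda_*-1})$.

The wave equation can be written as

$$\psi_{xy}=Q\psi,\qquad Q=\frac{r_{xy}}{2r}-\frac{r_xr_y}{4r^2}-\frac{\mu^2e^\sigma}4=\bar Q(z)+O(x^{-2b}z^{\lambda_*-1}),$$

where $\bar Q$ is the analytic background value. The difference $\psi-\psi_c$ has data $O(x^{-b_*})$, by (7), (19) and (23). A third use of Lemma 2 gives

$$\psi=\psi_c+O(x^{-b_*}),\qquad\sqrt r\,\phi_y=\partial_y\psi_c+O(y^{\lambda_*-1})\quad\text{at fixed }x. \tag{28}$$

Consider the rotating hole. Its damping rates, in units of $\kappa$, are $\beta(1+2j/\Delta)$ and $\beta'(1+2j/\Delta)$. The modes (17) take the form

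$$\sqrt{\bar r}\,\phi_1=x^{-\beta}Y_1(z),\qquad\sqrt{\bar r}\,\phi_2=y^{\beta'}Y_2(z),$$

with $Y_1$ and $Y_2$ smooth and positive. The smoothness of the slower mode at $y=0$ is the observation of [10].

Suppose $\beta'\le1/2$. Then $\beta'\le(1+1/\Delta)\beta$, so with $b$ close to $\beta$ we may choose

$$\beta'<\lambda_*<b_*<(1+2/\Delta)\beta<2b.$$

The space $W$ is spanned by the two modes (17). Their coefficients $c_1$ and $c_2$ in (19) are both non-zero on an open dense set of data. On this set (28) gives

$$\psi(x,0)\sim c_1Y_1(0)x^{-\beta}\quad(x\to\infty),\qquad\sqrt r\,\phi_y\sim c_2\beta'Y_2(0)y^{\beta'-1}\quad(y\to0).$$

By the criterion, $m$ grows as $y^{2\beta'-1}$, or as $\ln(1/y)$ if $\beta'=1/2$.

Suppose instead that $\beta'>1/2$. By (i) we need only consider $\beta\le1/2$. Now $\beta>\Delta/(2\Delta+2)$, so $(1+2/\Delta)\beta>1/2$. We may therefore choose

$$\tfrac12<\lambda_*<b_*<\min\big(\beta',(1+2/\Delta)\beta\big)<2b.$$

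Then $W$ contains only the smooth mode. By (28), $\phi_y=O(y^{\lambda_*-1})$ is square integrable. This proves (iii).

For the charged hole the modes are not explicit, and we perturb from $q=0$. Take

$$f=r^2-r_+^2-q^2\ln(r/r_+),\qquad r_0=r_+/2.$$

As $q\to0$, the inner radius tends to zero exponentially and $\kappa\to\infty$. The coefficients are $O(q^2)$-close to those of the neutral hole, at every order. By (11) and (14), uniformly in small $q$, the semigroups grow at most exponentially in $X_{n-1}$ and satisfy

$$\|T_q(v)\psi\|_n\le e^{-\Gamma v}\|\psi\|_n+Ce^{Cv}\|\psi\|_{n-1},\qquad\|(T_q(1)-T_0(1))\psi\|_{n-1}\le Cq^2\|\psi\|_n.$$

Together with the bound on the essential norm, these are the hypotheses of the theorem of Keller and Liverani [20]. It states that the eigenvalues of $T_q(1)$ outside any circle of radius greater than $e^{-\Gamma}$ converge to those of $T_0(1)$, with total multiplicities preserved. The corresponding projectors converge as maps from $X_n$ to $X_{n-1}$.

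At $q=0$, (16) gives a double eigenvalue at $-\Delta r_+$, and the next is at $-(\Delta+2)r_+$. Take $\gamma_*=(\Delta+1)r_+$, which is less than $2\alpha$ for small $q$. Then $W$ is two dimensional. Write a basis of the corresponding solutions as a column $\phi=e^{Sv}\Phi(r)$, with $S$ a real $2\times2$ matrix. It satisfies

$$(rf\Phi')'+S(2r\Phi'+\Phi)=\mu^2r\Phi. \tag{29}$$

By (16) and its $s$ derivative, the basis can be chosen so that, as $q\to0$,

$$\Phi\to\Phi_0=(r+r_+)^{-\Delta}\big(1,\ \ln(1+r_+/r)\big)^T \tag{30}$$

for $r\ge r_0$. Equation (29) then shows that $S$ converges, and that (30) holds in $C^1$ at every fixed $r>0$.

Put $B=-S/\kappa$. Its eigenvalues have small positive real parts. For $\psi=y^BY(z)$ the background equation is $zY''+(1+B)Y'=\bar QY$, and the Frobenius method gives

$$\sqrt{\bar r}\,\phi=x^{-B}Y_1(z)+y^BY_2(z). \tag{31}$$

The columns $Y_i$ are analytic, and $Y_i(0)=0$ only if $Y_i\equiv0$. We must show that neither vanishes when $q$ is small.

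Suppose that $Y_1\equiv0$ for a sequence $q\to0$, so that $\Phi$ is smooth at $r_-$. Fix a small radius $\rho$. The constants below are independent of $\rho$, once $q$ is small enough. Integrating (29) from $r_-$ gives, on $[r_-,\rho]$,

$$|r\Phi'|\le C\tau(r)\big(\max|\Phi|+\max|r\Phi'|\big),\qquad\tau=\frac{r-r_-}{|f|}.$$

By convexity of $f$, $\tau$ is increasing, so $\tau\le\tau(\rho)\le C\rho$. For small $\rho$ the last maximum is absorbed, leaving $|\Phi'|\le C(\tau/r)\max|\Phi|$.

At $\rho_1=\sqrt{r_-r_+}$ we have $|f|=\frac12(r_+-r_-)^2$. Hence $|f|$ is bounded below on $[\rho_1,\rho]$, and $\tau\le C\rho_1$ on $[r_-,\rho_1]$. It follows that

$$\int_{r_-}^\rho\frac\tau r\,dr\le C\rho_1\ln\frac{\rho_1}{r_-}+C\rho,$$

which is small. Therefore $\max|\Phi|\le2|\Phi(\rho)|$, and so $|\Phi'(\rho)|\le C|\Phi(\rho)|$. In the limit $q\to0$ this contradicts (30), since $|\Phi_0'(\rho)|$ grows as $1/\rho$ while $|\Phi_0(\rho)|$ grows only as $\ln(1/\rho)$.

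If instead $Y_2\equiv0$, then $e^{2Sr_*}\Phi$ is smooth at $r_-$, and it satisfies (29) with $S$ replaced by $-S$. Normalizing $r_*(\rho)=0$, the same argument again gives $|\Phi'(\rho)|\le C|\Phi(\rho)|$, and the same contradiction.

Thus $Y_1(0)$ and $Y_2(0)$ are non-zero for small $q$. On an open dense set of data, the coefficient vector in (19) then has $c\cdot Y_1(0)\neq0$ and $c\cdot BY_2(0)\ne0$. By (31),

$$\psi_c(x,0)=c\cdot x^{-B}Y_1(0),\qquad y\partial_y\psi_c=c\cdot By^BY_2(0)+O(y).$$

The leading terms are non-zero exponential polynomials in $\ln x$ and $\ln y$. Choose $\lambda'<\lambda_*<b_*<1/2$, with $\lambda'$ above the real parts of the eigenvalues of $B$.

The first expression is not $O(x^{-b_*})$. So by (28), $\phi(x,0)$ is non-zero for arbitrarily large $x$. The second, multiplied by $y^{-\lambda'}$, is not in $L^2(dy/y)$, whereas the corresponding error in (28) is. Hence $\int_0y^{1-2\lambda'}\phi_y^2dy$ diverges, and so does $\int_0\phi_y^2dy$. The criterion now proves (iv). ∎

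In summary, the mass inflation found in the shell models of [7,8] occurs for a self-gravitating scalar field when the charge or spin is small, and for rotating holes its threshold is exactly $r_+=(2\Delta+1)r_-$. For a heavy field it does not occur, and the evolution continues non-uniquely through a Cauchy horizon with any prescribed finite smoothness.

These results are classical, and concern small circularly symmetric data with $\mu>0$. Quantum effects may change the outcome [21]. We have not located the threshold charge, and we do not claim that the differentiability in (ii) is optimal: for a rotating hole, linear theory allows $k$ up to the larger exponent $\beta'$.
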